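\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}
\newcommand{\Ss}{\mathcal S}\newcommand{\Tt}{\mathcal T}
\newcommand{\cl}{\operatorname{Cl}}\newcommand{\Br}{\operatorname{Br}}
\newcommand{\zar}{\overline{\mathcal S}^{\rm zar}}

\begin{document}

\title{Regular images of Euclidean spaces in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carbone and Fernando uniformize semialgebraic sets in a way that respects their components connected by analytic paths, and Fernando proved that each such component is a Nash image of a Euclidean space. Gamboa asked in 1990 which sets are images of Euclidean spaces under \emph{regular} maps. We solve this problem for sets of dimension two, in any codimension: a $2$-dimensional semialgebraic set is a regular image of a Euclidean space if and only if it is connected by analytic paths and its Zariski closure is rational over $\C$. Three variables always suffice, and two do not.

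The Zariski closure need not be rational over $\R$. In particular, each connected component of the real locus of a geometrically rational surface has a surjective parametrization by real rational functions without real poles. This strengthens the recent theorem of Cheltsov, Loginov, Orlov and Prokhorov that such surfaces are unirational over $\R$.
\end{abstract}

\maketitle

\section{Introduction}

Resolution of singularities \cite{hi} parametrizes an algebraic variety by a non-singular one. Bierstone and Parusi\'nski \cite{bp} gave a version for closed semialgebraic sets. Carbone and Fernando \cite[Cor.1.10]{cf} improved the models to Nash manifolds with corners, possibly with some faces removed, and they need only one connected model for each component connected by analytic paths. If generic injectivity is given up, each of these models can be replaced by a Euclidean space, as Shiota had conjectured.

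\begin{thm}[Nash images, {\cite[Main Thm.1.4]{fe2}}]\label{nash}
A semialgebraic set of dimension $d$ is the image of $\R^d$ under a Nash map if and only if it is connected by analytic paths.
\end{thm}

The question behind this theorem is older and more rigid. Gamboa asked in 1990 for a characterization of the polynomial and of the regular images of Euclidean spaces, see \cite[Problem 1.1]{ffqu}. Fernando \cite{fe1} answered it in dimension one. In higher dimension the sets known to be regular images form explicit families, such as convex polyhedra and their interiors \cite{fgu} or the unions of `bricks' of \cite{fu}. We answer the question for regular maps in dimension two.

\subsection{Setting}
Varieties and morphisms are defined over $\R$, and smoothness refers also to complex points. A variety is \emph{rational} if it is birational over $\R$ to a projective space, and \emph{geometrically rational} if this holds over $\C$. A \emph{regular map} is a rational map that is defined at every real point of its source. A \emph{regular image} is the image of some $\R^n$ under a regular map. We write $\cl(\cdot)$ for the Euclidean closure and $\zar$ for the Zariski closure of $\Ss\subset\R^m$. The set $\Ss$ is \emph{connected by analytic paths} if any two of its points are the ends of an analytic path $[0,1]\to\Ss$.

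\subsection{Regular images of dimension two}

\begin{thm}[Characterization of regular images]\label{main}
For a semialgebraic set $\Ss\subset\R^m$ of dimension $2$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Ss$ is a regular image.
\item[(ii)] $\Ss$ is the image of a regular map $\R^3\to\R^m$.
\item[(iii)] $\Ss$ is connected by analytic paths and $\zar$ is geometrically rational.
\end{itemize}
\end{thm}

\begin{remarks}
(i) The set $\Ss$ need not be locally closed, and its boundary curves may have any genus.

(ii) The surface $\{x^4+y^4+z^4=1\}$ is a Nash image by Theorem \ref{nash}. It is not a regular image, because its projective closure is a K3 surface.

(iii) The set $\Ss:=\{x^4+y^4<1\}$ is a regular image of $\R^3$, but not of $\R^2$. Indeed, a regular map on $\R^2$ extends to a morphism on a blow-up of $\PP^2$ with centers outside $\R^2$. If its image were $\Ss$, the quartic $\cl(\Ss)\setminus\Ss$ would be dominated by a rational curve.

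(iv) We do not characterize polynomial images, nor regular images of dimension $\geq3$.\hfill$\blacksquare$
\end{remarks}

\subsection{Rational uniformization of domains}
A \emph{domain} of a smooth projective variety $X$ is a non-empty connected open semialgebraic subset of $X(\R)$. A domain $V$ of $Y$ \emph{covers} a domain $U$ of $X$ if there is a morphism $g:Y\to X$ such that $g(V)$ is a dense subset of $U$. The geometric core of Theorem \ref{main} is the following.

\begin{thm}[Rational uniformization of domains]\label{unif}
Every domain of a geometrically rational surface is covered by a domain of a rational variety.
\end{thm}

Even the existence of a dominant map from a rational variety was unknown until recently for minimal del Pezzo surfaces of degree one. Cheltsov, Loginov, Orlov and Prokhorov \cite[Thm.1.7 \& Cor.1.8]{clop} proved it by dominating these surfaces by del Pezzo surfaces of degree two. Theorem \ref{unif} requires considerably more. Such a surface has five real components, and a rational parametrization reaches only one of them. In addition, a parametrization has folds, so it may cover only part of that component, and inverse images of domains break into pieces. As in \cite{cf}, the main difficulty is connectedness.

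Our proof does not use \cite{clop}. We write the equation of the surface as a symmetric determinant. This provides a threefold that is both a conic bundle over the surface and a family of genus one curves. Multiplication on these curves moves the conics, and its iterates turn a rational curve into a dominant parametrization. Multiplication by an odd number can be undone along real paths. We therefore pull the given domain back first, and choose the rational curve afterwards.

\subsection{Applications}

\begin{cor}[Parametrization of real components]\label{comp}
Let $X$ be a smooth projective geometrically rational surface. Each connected component of $X(\R)$ is the image of a regular map $\R^3\to X(\R)$.
\end{cor}

\begin{cor}[Regular uniformization]\label{union}
Let $\Ss$ be a semialgebraic set of pure dimension $2$ with $r$ components connected by analytic paths. Then $\Ss$ is a finite union of regular images if and only if all irreducible components of $\zar$ are geometrically rational. In that case it is a union of $r$ regular images of $\R^3$.
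\end{cor}

\subsection{Structure of the article}
Section \ref{s2} contains the reduction to domains and three general tools. In Section \ref{s3} we construct regular maps onto subsets of rational varieties. We prove Theorem \ref{unif} for del Pezzo surfaces of degree two and conic bundles in Section \ref{s4}, and for del Pezzo surfaces of degree one in Section \ref{s5}. Theorem \ref{main} and the applications are deduced in Section \ref{s6}.

\section{Preliminary results}\label{s2}

We use freely resolution of singularities and of indeterminacies \cite{hi}, and the basic semialgebraic geometry in \cite{bcr}.

\subsection{Domains}\label{dom}
The relation `covers' is transitive. If $X'\to X$ is a birational morphism of smooth projective varieties, the inverse image of a domain $U$ is a domain that covers $U$. This is because the morphism is an isomorphism over the complement of a subset of codimension $\geq2$.

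The next lemma is a birational form of \cite[Thm.8.4]{fe2}, see also \cite[Thm.4.4]{cf}.

\begin{lem}\label{red}
Let $\Ss\subset\R^m$ be a $2$-dimensional semialgebraic set connected by analytic paths, with $\zar$ irreducible. There are a resolution $\varpi:X\to\PP^m$ of its projective closure and a domain $U$ of $X$ such that $\varpi(U)$ is a dense subset of $\Ss$.
\end{lem}
\begin{proof}
Start with any resolution. Choose an algebraic set $Z$ of dimension $\leq1$ such that $\varpi$ is an isomorphism over $\zar\setminus Z$ and $\Ss\setminus Z$ is a union of connected components of $\zar\setminus Z$. An analytic path that starts outside $Z$ meets $Z$ finitely many times, so $\Ss\setminus Z$ is dense in $\Ss$. Let $U$ be the interior of $\varpi^{-1}(\Ss)$ in $X(\R)$. It contains $\Ss\setminus Z$ as a dense subset. Blowing up points over $Z$ can only merge its components, so it is enough to merge two given ones.

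Join points of $\Ss\setminus Z$ in these components by an analytic path in $\Ss$. After finitely many blow-ups, the lifted path meets $\varpi^{-1}(Z)$ only at points near which this set is a smooth exceptional curve mapped to a point of $\Ss$. If the path crosses the curve, both sides and the curve lie in $\varpi^{-1}(\Ss)$, so the crossing point belongs to $U$. Otherwise the path returns to the side it came from. Thus, its ends lie in the same component of $U$.
\end{proof}

Let $D_1,\ldots,D_r\subset\cl(U)$ be closed simplices or cubes whose interiors $D_i^\circ$ lie in the domain $U$. Their \emph{bouquet} is the disjoint union of the $D_i$, together with a segment from a point of $D_1^\circ$ to a point of $D_i^\circ$ for each $i>1$. It is compact and contractible. We map it to $\cl(U)$ by the inclusions of the $D_i$ and by paths in $U$.

\subsection{Sprays}
A \emph{spray at} $y_0\in X(\R)$ is a rational map $\sigma:X\times\A^n\dashrightarrow X$, defined at $(y_0,0)$, such that $\sigma(\cdot,0)$ is the identity and $\sigma(y_0,\cdot)$ is a submersion at $0$. Sprays and their composition are due to Gromov \cite{gr}; see \cite{bk} for their use in real algebraic geometry.

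\begin{lem}\label{spray}
Let $X$ be a smooth projective variety with a spray at each real point. Let $\gamma:K\to X(\R)$ be a continuous map from a compact contractible space. There are a regular map $F:\R^N\to X(\R)$ and a continuous map $\widetilde\gamma:K\to\R^N$ such that $F\circ\widetilde\gamma=\gamma$ and $F$ is a submersion along $\widetilde\gamma(K)$.
\end{lem}
\begin{proof}
Embed an affine neighborhood of $X(\R)$ in an affine space. Write a spray at $y_0$ as $y+P(y,v)/Q(y,v)$, where $P(y,0)=0$ and $q(y):=Q(y,0)$ does not vanish at $y_0$. Substituting $q(y)v$ for $v$ and cancelling $q$, we obtain a spray at $y_0$ whose denominator equals $1$ for $v=0$. Substituting next $\varepsilon v/(1+|v|^2)$ for $v$, with $\varepsilon$ small, makes it regular. By compactness, a finite composition of such maps is a regular map $\sigma:X(\R)\times\R^n\to X(\R)$ that is a spray at every real point.

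The implicit function theorem provides a continuous map $\ell$ on a neighborhood of the diagonal such that $\sigma(y,\ell(y,y'))=y'$. Subdivide a homotopy from a constant map $\gamma_0\equiv y_0$ to $\gamma_j=\gamma$ into small steps $\gamma_i$. Define
$$
F(v_1,\ldots,v_{j+1}):=\sigma(\cdots\sigma(\sigma(y_0,v_1),v_2)\cdots,v_{j+1})
$$
and $\widetilde\gamma:=(\ell(\gamma_0,\gamma_1),\ldots,\ell(\gamma_{j-1},\gamma_j),0)$. The last variable makes $F$ a submersion along $\widetilde\gamma(K)$.
\end{proof}

The following argument is the one of \cite{gr,bb}.

\begin{lem}\label{blow}
A variety obtained from $\PP^N$ by blow-ups with smooth centers has a spray at each real point.
\end{lem}
\begin{proof}
We show inductively that each real point has a Zariski neighborhood isomorphic to an open subset of $\A^N$; translations then provide the spray. Consider a real point of an exceptional divisor. It is a normal direction at a real point $y$ of the center $Z$, which we view locally in $\A^N$. Put $d:=\dim Z$. After a general linear change of coordinates, the projection to $\A^{d+1}$ maps a neighborhood of $y$ in $Z$ isomorphically onto an open subset of a hypersurface $\{P=0\}$, and the given direction to a transversal one. Subtracting suitable functions of $x_1,\ldots,x_{d+1}$ from the other coordinates, we get $Z=\{P=x_{d+2}=\cdots=x_N=0\}$ near $y$. Our point lies in the chart with coordinates $x_1,\ldots,x_{d+1},x_{d+2}/P,\ldots,x_N/P$.
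\end{proof}

\subsection{Rational arcs}
Let $W$ be a smooth projective variety that is rationally connected over $\C$. Koll\'ar \cite[Thm.1.4]{ko3} proved that each real point of $W$ is the image of a real point under a morphism $\Gamma:\PP^1\to W$ with $\Gamma^*T_W$ ample. We combine this with the usual smoothing of chains of rational curves.

\begin{lem}\label{arcs}
Let $\Omega\subset W(\R)$ be open and connected, and let $N_1,\ldots,N_r\subset\Omega$ be non-empty open sets. There are a morphism $\Gamma:\PP^1\to W$ and an interval $I\subset\PP^1(\R)$ such that $\Gamma(I)$ lies in $\Omega$ and meets every $N_j$.
\end{lem}
\begin{proof}
Call \emph{arc} a pair $(\Gamma,I)$ with $\Gamma^*T_W$ ample, $I$ a closed interval and $\Gamma(I)\subset\Omega$. Two arcs with a common end define a morphism $\Gamma_0$ on the central fiber of the family $\{ab=\varepsilon\}\subset\PP^1\times\PP^1$, the intervals being $0\leq a\leq1$ and $0\leq b\leq1$. Let $p,q$ be the sections $a=1$ and $b=1$. By ampleness $H^1(\Gamma_0^*T_W(-p-q))=0$. Thus, the scheme of morphisms with prescribed values on $p,q$ is smooth over the $\varepsilon$-line at $\Gamma_0$ \cite[II.1.7]{ko1}. For small $\varepsilon>0$ we obtain an arc, with interval $\varepsilon\leq a\leq1$, that joins the two free ends and follows both given arcs as closely as we wish.

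Consequently, being joined by an arc is an equivalence relation on $\Omega$. Its classes are open: each point is an end of an arc, and by ampleness this end can be moved freely while the other one is kept fixed. Hence there is only one class. Join points of $N_1,\ldots,N_r$ successively and smooth the resulting chain.
\end{proof}

\subsection{Multiplication on genus one curves}\label{mult}
Let $E\to B$ be a smooth projective family of genus one curves and $H$ a divisor class of degree $d>0$ on the fibers. Write $[\tau]:=d\tau-H$, which is a point of the Jacobian of the fiber through $\tau\in E$. For a positive odd integer $k\equiv1\pmod d$ define
$$
h_k:E\to E,\quad \tau\mapsto\tau+\tfrac{k-1}{d}[\tau].
$$
These maps are a standard source of rational curves, see \cite{bt,km}. They are finite and \'etale, $[h_k(\tau)]=k[\tau]$ and $h_k\circ h_l=h_{kl}$. As $k$ is odd, $h_k:E(\R)\to E(\R)$ is a covering with $k$ sheets.

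Let $\gamma$ be a real Nash path in a variety that contains $E$ as an open subset, with both ends in $E$. It leaves $E$ at finitely many \emph{exceptional times}. We call $\gamma$ \emph{admissible} if the monodromy of the first homology of the fibers along its complexification is unipotent around each exceptional time.

\begin{lem}[Lifting of paths]\label{lift}
Outside its exceptional times, an admissible path has $k$ real lifts under $h_k$, pairwise distinct at each time, with the following property: near each exceptional time $s_0$ every lift is a meromorphic function of the real root $(s-s_0)^{1/k^2}$.
\end{lem}
\begin{proof}
Over a punctured disc around $s_0$, the sets $h_k^{-1}(\gamma(s))$ are torsors under $(\mathbb Z/k)^2$. The monodromy is an affine map with unipotent linear part, so its order divides $k^2$. After the substitution $s=s_0+r^{k^2}$ all branches are single valued and algebraic, hence meromorphic. A branch that is real for $r<0$ is also real for $r>0$. As $k^2$ is odd, this matches bijectively the $k$ real branches on both sides of $s_0$.
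\end{proof}

In particular, these lifts extend continuously across the exceptional times in any projective model of an open subset of $E$ that they meet. They also define a bijection between the real preimages of the two ends of $\gamma$.

\section{Regular images inside rational varieties}\label{s3}

We join all points of the target set to a base point by a family of polynomial paths, in the spirit of \cite{fu}. The first lemma selects, by means of a regular map, the paths that stay in the set.

\begin{lem}\label{newton}
Let $Z\subset\R^n$ be a non-empty semialgebraic set. Let $\Omega\subset\R^n\times\R$ be an open semialgebraic set that contains $Z\times(0,1]$ and $\R^n\times\{1\}$. There is a regular image that contains $Z\times\{0\}$ and is contained in $(Z\times\{0\})\cup\Omega$.
\end{lem}
\begin{proof}
{\sc Step 1.} \emph{We may assume $Z=f^{-1}(0)$ for a polynomial map $f$ that is a submersion along $Z$.} We may replace $Z$ by any set that projects onto it, and $\Omega$ by its inverse image. Thus, assume $Z$ is algebraic. By Noetherian induction it is a finite union of sets $\{f_1=\cdots=f_l=0,\,g\neq0\}$ along which the $df_i$ are independent. Replace $g\neq0$ by $ug=1$ with a new variable $u$. After adding variables, some free and some set equal to zero, all these systems $f^{(i)}$ have the same size. Let $L_i(w)$ be the Lagrange polynomials for the nodes $i$ and take $f:=(\sum_iL_i(w)f^{(i)},\prod_i(w-i))$.

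{\sc Step 2.} \emph{Newton's method.} Write $\langle z\rangle:=2+|z|^2$. Let $\delta$ be the minimum of $1$ and the distance to the complement of $\Omega$. Locally bounded semialgebraic functions on closed sets have polynomial growth. Applying this to $1/\delta$ in the variables $(z,1/s)$, we find an integer $c\geq1$ such that
$$
\delta(z,s)\geq(s/\langle z\rangle)^c\quad\text{on }(Z\times(0,1])\cup(\R^n\times\{1\}).
$$
Let $J$ be the Jacobian matrix of $f$. The map $\nu(z):=z-J^t(JJ^t+|f|^2I)^{-1}f$ is regular and fixes $Z$ pointwise, and $|f\circ\nu|=O(|f|^2)$ locally along $Z$. Let $\rho$ be its $j$th iterate, where $2^j\geq2c+1$, and denote by $z'$ a point of $Z$ nearest to $\rho(z)$. By polynomial growth there is an integer $b\geq1$ such that for all $z\in\R^n$
$$
|\rho(z)-z'|\leq\langle z\rangle^b|f(z)|^{2c+1},\qquad \langle\rho(z)\rangle\leq\langle z\rangle^b,\qquad\langle z'\rangle\leq\langle z\rangle^b.
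$$
Put $e:=b+bc+c+1$, $w:=\langle z\rangle^{2e+bc}|f|^2$ and $s:=w/(1+w)$. The regular map $\Psi:=(\rho,s)$ sends $z\in Z$ to $(z,0)$. If $0<|f(z)|\leq\langle z\rangle^{-e}$, then $s\geq|f|^2/\langle z\rangle$, so
$$
|\rho(z)-z'|<|f|^{2c}\langle z\rangle^{-c-bc}\leq\delta(z',s).
$$
If $|f(z)|>\langle z\rangle^{-e}$, then $0<1-s<\langle z\rangle^{-bc}\leq\delta(\rho(z),1)$. In both cases $\Psi(z)\in\Omega$.
\end{proof}

\begin{lem}\label{rat}
Let $V$ be a domain of a rational variety $Y$. Every semialgebraic set $\Tt$ with $V\subset\Tt\subset\cl(V)$ is the image of a regular map $\R^n\to Y(\R)$ for some $n$.
\end{lem}
\begin{proof}
Given a birational morphism $g:Y'\to Y$, we may replace $V$ by $V':=g^{-1}(V)$ and $\Tt$ by $\cl(V')\cap g^{-1}(\Tt)$, which maps onto $\Tt$. Thus, we may assume that $Y$ is as in Lemma \ref{blow} and that the boundary of $V$ lies in a normal-crossings divisor. In the terminology of \cite{cf}, $\Tt$ is then a chessboard set. In particular, $\cl(V)$ is a finite union of closed coordinate cubes $D_i$ with $D_i^\circ\subset V$.

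Apply Lemma \ref{spray} to their bouquet. We obtain a regular map $F:\R^N\to Y(\R)$ and continuous sections $\widetilde\gamma_i$ over the $D_i$, along which $F$ is a submersion. All the sets $\widetilde\gamma_i(D_i^\circ)$ lie in one component $\widetilde V$ of $F^{-1}(V)$, and we may assume $0\in\widetilde V$.

Fix $x\in D_i$. Near $\widetilde\gamma_i(x)$ the set $F^{-1}(D_i^\circ)$ is connected, so it is contained in $\widetilde V$. Hence there is a smooth path $z$ with $z(0)=\widetilde\gamma_i(x)$, $z(1)=0$ and $z((0,1])\subset\widetilde V$, such that $(F\circ z)'(0)$ points strictly into $D_i$. Every path that is $C^1$-close to $z$ and starts in $F^{-1}(D_i)$ lies in $F^{-1}(V)$ for $0<s\leq1$. Thus, we may take $z$ polynomial. The paths $z(s)+(1-s)v$, with $v$ small, do the same job for all points of $D_i$ near $x$. By compactness, one bound $d$ for the degrees works for all points of $\cl(V)$.

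Identify with $\R^n$ the space of polynomial paths $z$ of degree $\leq d$ with $z(1)=0$. Define $G(z,s):=F(z(s))$, $\Omega:=G^{-1}(V)$ and
$$
Z:=\{z:\ G(z,0)\in\Tt,\ \{z\}\times(0,1]\subset\Omega\}.
$$
We have shown $G(Z\times\{0\})=\Tt$, so $G$ maps the regular image of Lemma \ref{newton} onto $\Tt$.
\end{proof}

\begin{lem}[Number of variables]\label{var}
A regular image of dimension $d$ is a regular image of $\R^{d+1}$.
\end{lem}
\begin{proof}
Let $F:\R^n\to\R^m$ be the given map. Choosing a semialgebraic section, we find an algebraic set $Z\subset\R^n$ of dimension $d$ with $F(Z)=F(\R^n)$. Regular functions on an algebraic subset of $\R^{d+1}$ extend to $\R^{d+1}$. Thus, it is enough to prove: \emph{every algebraic set $Z$ of dimension $\leq d$ is the image of an algebraic subset of $\R^{d+1}$ under a regular map.} We use induction on $d$, starting with the empty set.

By Noether normalization and the primitive element theorem, outside an algebraic subset $Z'$ of dimension $<d$ the set $Z$ is biregularly isomorphic to $\{f(x,w)=0,\,g(x)\neq0\}\subset\R^d\times\R$, with $f$ monic of some degree $l$ in $w$. Choose a polynomial $P(x)$ such that $P>|w|$ on $\{f=0\}$. The map $(x,w)\mapsto(x,w+P+g^{-2})$ identifies the previous set with the zero set of the polynomial $g^{2l}f(x,w-P-g^{-2})$, which lies in $\{w>0\}$. By induction, $Z'$ is the image of an algebraic subset of $\R^d\times\{-1\}$. Take the union of these two disjoint sets.
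\end{proof}

\section{Del Pezzo surfaces of degree two and conic bundles}\label{s4}

We use Comessatti's classification in the following form.

\begin{fact}[{\cite[Thm.2.2, Cor.3.4 \& Thm.4.5]{ko2}}]\label{class}
A smooth projective geometrically rational surface with a real point is birational to one of the following surfaces $X$:
\begin{itemize}
\item[(i)] The plane $\PP^2$.
\item[(ii)] A conic bundle over $\PP^1$ whose real locus consists of at least two spheres, lying over disjoint closed intervals. Its singular fibers lie over the ends of these intervals.
\item[(iii)] A del Pezzo surface of degree $2$ or $1$ with Picard number one.
\end{itemize}
Two conic bundles over $\PP^1$ whose real loci have the same image in $\PP^1(\R)$ are birational.
\end{fact}

By \S\ref{dom}, it is enough to prove Theorem \ref{unif} for a domain $U$ of a surface $X'$ endowed with a birational morphism $X'\to X$ to one of these models. Case (i) is trivial.

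\begin{proof}[Proof of Theorem {\rm\ref{unif}} in degree two]
Let $X$ be a del Pezzo surface of degree $2$, of any Picard number. It is a double plane branched along a smooth quartic, and its anticanonical curves are the inverse images of the lines. Such a surface is unirational if it has a rational point that lies neither on the ramification curve nor on four exceptional curves \cite[Cor.3.3]{stv}. As $X(\R)$ is Zariski dense, there is a dominant map $\phi:\A^2\dashrightarrow X$.

If $p,y$ have distinct images in $\PP^2$ and the anticanonical curve through them is smooth, let $\iota_p(y)$ be its point linearly equivalent to $2p-y$. Each $\iota_p$ is an involution. Fix $y_0\in X(\R)$; a general anticanonical curve through $y_0$ is smooth. For general $a\in\R^2$, the map $\phi$ is \'etale at $a$, and the points $y_0$, $p_0:=\phi(a)$ and $y_1:=\iota_{p_0}(y_0)$ have distinct images in $\PP^2$. The anticanonical curves through $y_1$ form a fibration near $p_0$ and near $y_0$. The map $p\mapsto\iota_p(y_1)$ preserves them and is \'etale on the smooth ones, so it is \'etale at $p_0$. Consequently, $(y,v)\mapsto\iota_{\phi(a+v)}(\iota_{p_0}(y))$ is a spray at $y_0$.

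Triangulate $\cl(U)$ compatibly with $U$. Apply Lemma \ref{spray} to the map from the bouquet of the closed triangles to $X(\R)$. Let $Y^\circ\subset\A^N$ be the open set where the resulting map $F$ is a smooth morphism. The variety $Y^\circ\times_XX'$ is smooth and rational, and the bouquet lifts to it. Choose a smooth projective compactification $Y$ on which the projection extends to a morphism $g:Y\to X'$. The lifted segments and open triangles lie in a single component of $g^{-1}(U)$, and this component covers $U$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{unif}} for conic bundles]
Let $X_0$ be the sphere over which $U$ lies and $I$ its interval. Choose a map $\PP^1\to\PP^1$ of degree two whose real image is a slightly larger interval, and let $\widehat X\to\PP^1$ be the induced conic bundle. The morphism $\widehat X\to X$ is \'etale at real points, and $\widehat X(\R)$ consists of two copies of $X_0$, lying over disjoint intervals $I_1,I_2$. Thus, $U$ is covered by a domain of a resolution of $\widehat X\times_XX'$.

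Choose linearly independent binary quadratic forms $q_1,q_2,q_3$ such that $\{q_i\geq0\}=I_i$ for $i=1,2$ and $q_3$ is negative definite. The surface
$$
\{q_1x_1^2+q_2x_2^2+q_3x_3^2=0\}\subset\PP^1\times\PP^2
$$
is smooth. Its anticanonical map is the projection to $\PP^2$, which is finite of degree two, so it is a del Pezzo surface of degree $2$. Its real locus has image $I_1\cup I_2$, so it is birational to $\widehat X$ by Fact \ref{class}. The previous case applies.
\end{proof}

\section{Del Pezzo surfaces of degree one}\label{s5}

Let $X$ be a del Pezzo surface of degree $1$ with Picard number one. We refer to \cite[\S8.8]{do} for its geometry over $\C$. It has an equation
$$
y^2=F(x,t):=x^3+a_2(t)x^2+a_4(t)x+a_6(t)
$$
in $\PP(1,1,2,3)$, where $a_i$ is a form of degree $i$ in $t=(t_0,t_1)$. Let $O$ be the point $t=0$ and let $Q$ be the quadric cone $\PP(1,1,2)\subset\PP^3$ without its vertex. Then $X\setminus\{O\}$ is a double cover of $Q$, branched along the smooth irreducible curve $C:=\{F=0\}$. Fix a connected component $X_0$ of $X(\R)$.

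\subsection{A symmetric determinant}

\begin{lem}\label{det}
There is a real symmetric $3\times3$ matrix $M=xB+A_t$, with $B$ constant and $A_t$ quadratic in $t$, such that $\det M=F$ and $M$ has signature $(1,2)$ at some point of $X_0\setminus\{O\}$.
\end{lem}
\begin{proof}
The $(-1)$-curves of $X_\C$ have classes $-K_X+\alpha$, where $\alpha$ is a root of $K_X^\perp\cong E_8$. Both complex conjugation and the involution $y\mapsto-y$ act on $K_X^\perp$ as $-1$. Thus, each $(-1)$-curve has equations $x=q(t)$, $y=\sqrt{-1}\,c(t)$ with $q,c$ real, and $F(q,t)=-c^2$.

Take three pairwise orthogonal roots and a general point $p\in X_0$. For two of them, with forms $q_1,c_1$ and $q_2,c_2$, we have $(x-q_1)(x-q_2)>0$ at $p$. The two curves have intersection number $1$, so $q_1\neq q_2$ and $l_1:=\gcd(q_1-q_2,c_1-c_2)$ is linear. Write $q_1-q_2=2l_1l_2$. As this form divides $c_1^2-c_2^2$, the form $l_2$ divides $c_1+c_2$. Consequently, there are quadratic forms $b_1,b_2$ such that $c_1=l_2b_1-l_1b_2$ and $c_2=l_2b_1+l_1b_2$. Translate $x$ so that $q_1=-q_2=l_1l_2$, and put
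$$
M:=\begin{pmatrix}l_1^2&x&b_1\\x&l_2^2&b_2\\b_1&b_2&-x-a_2\end{pmatrix}.
$$
The polynomials $\det M$ and $F$ have the same coefficients of $x^3$ and $x^2$, and they agree for $x=\pm l_1l_2$, so they are equal. At $p$ the determinant is positive and the upper left $2\times2$ minor is negative, which gives the signature.
\end{proof}

We identify symmetric matrices with quadratic forms. Observe that $\det B=1$. As $C$ is smooth, $M$ has rank $2$ at each $p\in C$. If $z_p$ spans its kernel, then $dF$ at $p$ is a non-zero multiple of $dM(z_p)$.

\begin{lem}\label{quad}
Let $z$ range over the complex conic $\{B=0\}$. The expression $A_t(z)$ does not vanish identically for any fixed $t$, nor for any fixed $z$. For all but finitely many $z$ it has two distinct roots $t$.
\end{lem}
\begin{proof}
If it vanishes identically for a fixed $t$, then $A_t$ is a multiple of $B$ and $M$ vanishes at a point of $Q$, which is impossible. If it vanishes identically for a fixed $z$, then $M(z)\equiv0$, so the vector $Mz$ takes values in a plane. Its two components have a common zero on the cone, which is not the vertex because $Bz\neq0$. At that point $F=0$ and $dF=0$, a contradiction.

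For general $t$ the cubic $\det(xB+A_t)$ has distinct roots, so the conics $B$ and $A_t$ are transversal. Thus, the curve $\{A_t(z)=0\}\subset\{B=0\}\times\PP^1$ is reduced, and so is its general fiber over $z$.
\end{proof}

\subsection{The threefold of lines}
Consider the family of quadric surfaces $w^2+M(z)=0$ over $Q$, where $w$ has weight one. Let $T$ be the variety of lines contained in its fibers. The discriminant $C$ is smooth and the singular fibers have corank one. In this situation $T\to Q$ factors as a smooth conic bundle over the discriminant double cover \cite[Prop.3.3]{hvv}:
$$
\pi:T\to X\setminus\{O\}.
$$
A quadric of signature $(2,2)$ has real lines in both rulings. As $X_0\setminus\{O\}$ is connected, Lemma \ref{det} shows that $T(\R)$ is a circle bundle over it.

A point of $T$ over $(x,t)$ is the graph of a linear form $\phi$ on a plane $\Lambda\subset\C^3$ such that $\phi^2=-M|_\Lambda$. Sending it to $\Lambda$ defines a morphism $f:T\to\check\PP^2$. The fiber $E_\Lambda$ of $f$ is a double cover of $\overline E_\Lambda:=\{\det(M|_\Lambda)=0\}\subset Q$. The $\overline E_\Lambda$ are the classical contact curves of a symmetric determinant, compare \cite[Ch.4]{do}.

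\begin{lem}\label{three}
The morphisms $\pi$ and $f$ have the following properties.
\begin{itemize}
\item[(i)] For each $p\in X\setminus\{O\}$ the set $R_p:=f(\pi^{-1}(p))$ is an irreducible curve, and the assignment $p\mapsto R_p$ has finite fibers. No fiber of $f$ has dimension greater than one.
\item[(ii)] Over a dense Zariski open set $\Pi\subset\check\PP^2$, the map $f$ is a smooth projective family of genus one curves with non-constant $j$-invariant. The function $t$ has degree $4$ on these curves.
\item[(iii)] There is a finite set $\Xi\subset\check\PP^2$ such that every real Nash path in $T\setminus f^{-1}(\Xi)$ with ends over $\Pi$ is admissible.
\item[(iv)] If $\Lambda\in\Pi$, then $df(\ker d_\tau\pi)$ is a line for each $\tau\in E_\Lambda$, and this line is not constant in $\tau$.
\end{itemize}
\end{lem}
\begin{proof}
(i) If $y(p)\neq0$, then $R_p$ is the dual conic of $M(p)$, so it determines $M(p)$ up to a scalar. The map $[M]:\PP(1,1,2)\to\PP^5$ is a morphism defined by sections of an ample bundle, hence it is finite. If $p\in C$, then $R_p$ is the pencil of planes through $z_p$. If infinitely many points of $C$ had the same kernel $z$, the entries of $Mz$ would vanish on $C$. Having degree $2$, they would vanish identically, and so would $F$. The last assertion follows from the formulas below and Lemma \ref{quad}.

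(ii) Let $z,z'$ be the two points of $\{B=0\}$ in $\PP(\Lambda)$. If $z\neq z'$, normalize $B(z,z')=1$. Then
$$
\det(M|_\Lambda)=A_t(z)A_t(z')-(x+A_t(z,z'))^2.
$$
If $z=z'$, this determinant is linear in $x$, with leading coefficient a non-zero multiple of $A_t(z)$. In both cases its discriminant $\Delta_\Lambda(t)$, as a quadratic polynomial in $x$, is a non-zero multiple of $A_t(z)A_t(z')$.

Let $\Pi$ be the set where $\Delta_\Lambda$ has four distinct roots, which is non-empty by Lemma \ref{quad}. Over $\Pi$ the curves $\overline E_\Lambda$ form the smooth family $\eta^2=\Delta_\Lambda(t)$, and $M|_\Lambda$ has rank one along them. Hence $f^{-1}(\Pi)$ is an \'etale double cover of this family. On each fiber the cover is obtained by extracting a square root of $-A_t(z)$. It is connected, because $A_t(z)$ is neither a square nor $\Delta_\Lambda$ times a square. When $z'$ tends to a general $z$, the four roots collide in pairs and $j$ tends to infinity.

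(iii) By Lemma \ref{quad}, the set $\Xi$ of planes $\Lambda$ such that $\Delta_\Lambda$ has a root of multiplicity $\geq3$ is finite. Outside $\Xi$ the curves $\eta^2=\Delta_\Lambda(t)$ have at worst nodes, so the local monodromy along any disc is unipotent. The same holds for the isogenous curves $E_\Lambda$.

(iv) The \'etale cover in (ii) shows that $f|_{\pi^{-1}(p)}$ is an immersion over $\Pi$. The tangent line to $R_p$ at $\Lambda$ is the pencil of planes through the kernel $\alpha z+\alpha'z'$ of $M(p)|_\Lambda$. This kernel satisfies $\alpha^2A_t(z)=\alpha'^2A_t(z')$, so it varies with $t$.
\end{proof}

\subsection{Chains}
Write $T^\circ:=f^{-1}(\Pi)$. Let $h:=h_5:T^\circ\to T^\circ$ be the map of \S\ref{mult} for the class $H$ of the fibers of $t$. Define the variety of \emph{chains}
$$
T_n:=\{(\tau_1,\ldots,\tau_n)\in(T^\circ)^n:\ \pi(\tau_{i+1})=\pi(h(\tau_i))\text{ for }1\leq i<n\}.
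$$
The \emph{start} $b:=\pi(\tau_1)$ and the \emph{end} $e:=\pi(h(\tau_n))$ are smooth morphisms $T_n\to X$. Each $T_{i+1}$ is an open subset of a conic bundle over $T_i$. Thus, $T_n$ is smooth and irreducible, and its projective models are rationally connected over $\C$ \cite{ghs}. Each $\tau\in T^\circ$ defines a chain $c_n(\tau):=(\tau,h(\tau),\ldots,h^{n-1}(\tau))$.

\begin{lem}\label{chain}
After shrinking $\Pi$, there are an integer $n_0$ and a closed subvariety $\Theta\subset T^\circ$, finite and \'etale over $\Pi$, with $h(\Theta)\subset\Theta$ and the following property: $(b,e):T_n\to X\times X$ is a submersion at $c_n(\tau)$ whenever $n\geq n_0$ and $\tau\notin\Theta$.
\end{lem}
\begin{proof}
Consider in the tangent space at $\tau$ the subspace
$$
P_n(\tau):=\sum_{i=0}^n(d_\tau h^i)^{-1}(\ker d_{h^i(\tau)}\pi).
$$
A tangent vector $(v_1,\ldots,v_n)$ to the fiber of $b$ at $c_n(\tau)$ is subject only to $v_1\in\ker d\pi$ and $v_{i+1}-dh(v_i)\in\ker d\pi$. Its image under $de$ is $d\pi(dh(v_n))$. Hence $(b,e)$ is a submersion at $c_n(\tau)$ if $\dim P_n(\tau)=3$. The closed sets $Z_n:=\{\dim P_n\leq2\}$ decrease, so they equal a fixed set $Z$ for $n\geq n_0$, and $h(Z)\subset Z$.

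Suppose $Z=T^\circ$ and fix $\Lambda\in\Pi$. A non-constant function on $E_\Lambda$ is not $h$-invariant. By Lemma \ref{three}(iv), $P_1(\tau)$ is therefore a plane transversal to $E_\Lambda$ for general $\tau\in E_\Lambda$. These planes extend to a subbundle of rank two of the tangent bundle of $T$ along $E_\Lambda$. It is invariant under $dh$, because $\dim P_2\leq2$. The points where it is not transversal to $E_\Lambda$ form a finite set that equals its own inverse image under $h$. As $h$ is \'etale of degree $25$, this set is empty. Thus, the Kodaira--Spencer map vanishes at every $\Lambda\in\Pi$, which contradicts Lemma \ref{three}(ii).

Consequently, we can shrink $\Pi$ so that $Z$ is finite over it. The fibers of $Z$ have bounded cardinality and are stable under $h$. As $[h(\tau)]=5[\tau]$, there is an integer $N\geq1$ such that $Z\subset\Theta:=\{N[\tau]=0\}$.
\end{proof}

By Lemma \ref{three}(i) only finitely many fibers of $\pi$ miss $T^\circ$. The chains do not reach the corresponding points of $X$, nor the point $O$. We next move the domain away from these points by means of a Halphen pencil.

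\subsection{Avoiding a finite set}

\begin{lem}\label{avoid}
Let $\Sigma\subset X(\R)$ be finite, $X'\to X$ a birational morphism and $U$ a domain of $X'$. There are a birational morphism $X''\to X$ and a domain $U'$ of $X''$ that covers $U$, such that the image of $\cl(U')$ in $X$ does not meet $\Sigma$.
\end{lem}
\begin{proof}
{\sc Step 1.} \emph{The pencil.} Choose a general point $p_0\in C(\R)$. Take coordinates such that $p_0=\{t_0=x=0\}$ and $t_0^2$ divides $a_6$. The planes $x=\lambda t_0^2$ are tangent to $C$ at $p_0$, and they meet $C$ in addition at the roots of the quartic $G_\lambda:=F(\lambda t_0^2,t)/t_0^2$. On the blow-up $\widetilde X$ of $X$ at $p_0$ they define the pencil of curves $\eta^2=G_\lambda(t)$, where $y=t_0\eta$. For odd $k$ let $h_k$ be the map of \S\ref{mult} on the smooth members, for the degree two class of the fibers of $t$.

\emph{No $G_\lambda$ has a root of multiplicity $\geq3$.} Otherwise, as $p_0$ varies, we get a non-constant analytic family of planes whose intersection with $C$ contains a divisor $2p_0+3p_1$. We have $p_1\neq p_0$, because a general osculating plane has contact $3$. The derivative of the family is a second plane that contains $p_0+2p_1$. The line common to both planes meets the cone in length $\geq3$, so it is a ruling, tangent to $C$ at $p_1$. There are finitely many such rulings and they miss $p_0$, a contradiction.

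\emph{Each $p\in\Sigma\setminus\{O\}$ lies on a smooth member.} The projection of the cone from the image of $p$ maps $C$ birationally onto a plane curve. A general tangent line of this curve has one simple contact, and it meets the curve transversally elsewhere.

\emph{The member $\lambda=\infty$.} Substitute $\lambda=\mu^{-2}$, $x=u^2$, $t_0=\mu u$ and $y=u\eta'$. The pencil becomes
$$
\eta'^2=F(u^2,\mu u,t_1)/u^2.
$$
This family is smooth at $\mu=0$, because $F(x,0,1)$ has distinct roots. It maps to $X$ by a local isomorphism at each of the two points $O_1,O_2$ where $\mu=t_1=0$, and both lie over $O$. The involution $(\mu,u,\eta')\mapsto(-\mu,-u,-\eta')$ has no fixed point on the central fiber. Thus, it acts there as a translation of order two, which exchanges $O_1$ and $O_2$. It follows that the monodromy at $\lambda=\infty$ is trivial. As $O_1+O_2\sim H$, it also follows that $h_k$ preserves $\{O_1,O_2\}$.

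In summary, all local monodromies of the pencil are unipotent, and $h_k:\widetilde X\dashrightarrow\widetilde X$ is a local isomorphism at each point of $\Sigma$.

{\sc Step 2.} \emph{Choice of a lift.} We may assume that $X'$ dominates $\widetilde X$. Let $X^\circ\subset\widetilde X$ be the part of the smooth family over which $X'\to\widetilde X$ is an isomorphism. Triangulate $\widetilde X(\R)$ compatibly with $U\cap X^\circ$, and let $D_1^\circ,\ldots,D_r^\circ$ be the open triangles in this set. Join a fixed point of $D_1^\circ$ to a point of each other $D_i^\circ$ by a Nash path $\gamma_i$ in $U$. In $\widetilde X$ these paths are admissible, and each takes every value at most $c$ times, for some $c$. By Lemma \ref{lift}, each of the $k$ real preimages of the fixed point determines a lift under $h_k$ of all paths and triangles. Different choices give different lifts of each of them.

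Fix $p\in\Sigma$. An open triangle is locally connected at each point of its closure, and $h_k$ is a local homeomorphism at $p$. Hence at most one lift of $D_i^\circ$ is adherent to $p$. For the same reason at most $c$ lifts of $\gamma_i$ pass through $p$. If $k>r(c+1)\,\#\Sigma$, the closure of one of the $k$ lifted configurations misses $\Sigma$.

Resolve $h_k$ to a morphism $g:X''\to X'$ without modifying $h_k^{-1}(X^\circ)$. The lifted paths are continuous in $X''$ and lie in $g^{-1}(U)$. Take as $U'$ the union of the lifted triangles and of small connected open semialgebraic neighborhoods of the lifted paths.
\end{proof}

\subsection{Proof of Theorem \ref{unif} in degree one}

\begin{proof}
{\sc Step 1. Initial preparation.} Construct $T$, $\Pi$ and $\Theta$ for each component of $X(\R)$. Let $\Sigma$ consist of $O$ and the real points whose fiber under $\pi$ misses $T^\circ$ in one of these constructions. By Lemma \ref{avoid} we may assume that $\cl(U)$ lies over $X_0\setminus\Sigma$ for some component $X_0$. From now on we use the threefold $T$ attached to $X_0$.

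{\sc Step 2. Lifting to $T$.} Let $T_U\to U$ be the circle bundle induced by $T(\R)$. By Lemma \ref{three}(i) its points over $\Xi$ form a set of dimension $\leq1$, so their complement $T_U^*$ is connected.

Triangulate $\cl(U)$ compatibly with $U$. If the triangles are small enough, the map from each closed triangle $D_i$ to $X$ has a continuous semialgebraic lift $\sigma_i:D_i\to T^\circ(\R)$. Choose $x_i\in D_i^\circ$ and Nash paths $\gamma_i$ in $T_U^*$ from $(x_1,\sigma_1(x_1))$ to $(x_i,\sigma_i(x_i))$. Their projections to $T$ are admissible by Lemma \ref{three}(iii).

{\sc Step 3. Lifting under $h^n$.} By Lemma \ref{lift}, each of the $5^n$ real points of $h^{-n}(\sigma_1(x_1))$ determines lifts of the paths and of the maps $\sigma_i$. Different points give different lifts $\widetilde\sigma_i$ of $\sigma_i$.

Suppose $\widetilde\sigma_i(x)\in\Theta$, so $\sigma_i(x)\in\Theta$. Both $\Theta$ and $h^{-n}(\Theta)$ are finite and \'etale over $\Pi$, so $\Theta$ is open and closed in $h^{-n}(\Theta)$. Thus, $\widetilde\sigma_i$ maps into $\Theta$ the whole component of $\sigma_i^{-1}(\Theta)$ that contains $x$. The number of lifts of $\sigma_i$ that meet $\Theta$ is therefore at most the degree of $\Theta\to\Pi$ times the number of components of $\sigma_i^{-1}(\Theta)$. This bound does not depend on $n$. Fix a large $n\geq n_0$ and a choice of lifts such that no $\widetilde\sigma_i$ meets $\Theta$.

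{\sc Step 4. A rational curve of chains.} Put $W^\circ:=T_n\times_XX'$, where the product is taken with respect to $e$. Let $W$ be a smooth projective compactification on which the projection extends to a morphism $e':W\to X'$. Composing the chosen lifts with $c_n$, we obtain continuous sections
$$
w_i:D_i\to W^\circ(\R),\quad x\mapsto(c_n(\widetilde\sigma_i(x)),x)
$$
of $e'$. We also obtain paths in $e'^{-1}(U)$ from $w_1(x_1)$ to $w_i(x_i)$, which are continuous at the exceptional times by Lemma \ref{lift}. Hence all the sets $w_i(D_i^\circ)$ lie in one component $\Omega$ of $e'^{-1}(U)\subset W(\R)$.

Let $x\in D_i$. By Lemma \ref{chain}, $(b,e')$ is a submersion at $w_i(x)$. This point therefore has a neighborhood $N_x\times R$ in $W^\circ(\R)$ on which $(b,e')$ is a submersion, $e'$ is the projection onto an open neighborhood $N_x$ of $x$, and $b$ depends only on the second factor. We choose it so that $R$ and $N_x\cap D_i^\circ$ are connected. The \emph{box} $(N_x\cap D_i^\circ)\times R$ is then an open subset of $\Omega$. Each of its \emph{slices} $(N_x\cap D_i^\circ)\times\{\rho\}$ is connected, lies in a fiber of $b$ and maps onto $N_x\cap D_i^\circ$.

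As the $D_i$ are compact, the images of finitely many boxes cover $\bigcup_iD_i^\circ$. By Lemma \ref{arcs} there are $\Gamma:\PP^1\to W$ and an interval $I$ such that $\Gamma(I)$ lies in $\Omega$ and meets all these boxes.

{\sc Step 5. The rational variety.} Put $Y_0:=\Gamma^{-1}(W^\circ)$ and $Y_j:=Y_0\times_XT_j$, where the products are taken with respect to $b\circ\Gamma$ and $b$. We claim: \emph{each $Y_j$ with $j\leq n$ is rational}.

The conic bundle $\pi$ defines a class in $\Br(X\setminus\{O\})$. The Brauer group of a smooth variety injects into that of its function field, and it does not change when a subset of codimension $\geq2$ is removed. In addition, $\Br(\A^N_\R)=\Br(\R)$; see \cite[Ch.3 \& 6]{cts} for these facts. Thus, the class extends to $X$. Suppose $Y_j$ is rational and $j<n$. A rational map $\A^N\dashrightarrow X$ is defined outside codimension two, so the pull-back of the class to $Y_j$ is constant. The variety $Y_{j+1}$ is open in the induced conic bundle over $Y_j$, and it has a real point provided by $\Gamma$. Hence the constant class is zero and $Y_{j+1}$ is rational, as claimed.

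Let $Y_n^{\rm sm}\subset Y_n$ be the open set where the end map to $X$ is smooth. It contains all points at whose chain $(b,e)$ is a submersion. The variety $Y^\circ:=Y_n^{\rm sm}\times_XX'\subset Y_0\times W^\circ$ is smooth and rational. Let $Y$ be a smooth projective compactification on which the projection extends to a morphism $g:Y\to X'$.

The map $\lambda\mapsto(\lambda,\Gamma(\lambda))$ extends to a morphism $\PP^1\to Y$, whose composition with $g$ is $e'\circ\Gamma$. It sends $I$ into one component $V$ of $g^{-1}(U)\subset Y(\R)$. If $\Gamma(\lambda)$ lies in a box, with $\lambda\in I$, the product of $\{\lambda\}$ with the slice through $\Gamma(\lambda)$ is a connected subset of $g^{-1}(U)$ that meets $V$. Consequently, $\bigcup_iD_i^\circ\subset g(V)\subset U$, so $V$ covers $U$.
\end{proof}

\section{Proof of Theorem \ref{main} and applications}\label{s6}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
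Conditions (i) and (ii) are equivalent by Lemma \ref{var}. If (i) holds, the images of segments connect $\Ss$. In addition, $\zar$ is unirational, so it is geometrically rational by Castelnuovo's theorem.

Assume (iii) and take $\varpi:X\to\PP^m$ and $U$ as in Lemma \ref{red}. By Theorem \ref{unif} there are a domain $V$ of a rational variety $Y$ and a morphism $g:Y\to X$ such that $\psi:=\varpi\circ g$ maps $V$ onto a dense subset of $\Ss$. As $\cl(V)$ is compact, $\psi$ maps $\Tt:=\cl(V)\cap\psi^{-1}(\Ss)$ onto $\Ss$. By Lemma \ref{rat}, $\Tt$ is the image of a regular map $\R^n\to Y(\R)$. Its composition with $\psi$ is a regular map $\R^n\to\R^m$ with image $\Ss$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{comp}}]
Embed an affine neighborhood of $X(\R)$ in an affine space. A component of $X(\R)$ is a connected Nash manifold, so it is connected by analytic paths. It is Zariski dense in $X$, so Theorem \ref{main} applies.
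\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{union}}]
If $\Ss$ is a finite union of regular images, each irreducible component of $\zar$ is the Zariski closure of one of them, so it is geometrically rational. Conversely, the components of $\Ss$ connected by analytic paths have dimension two, see \cite[Thm.9.2]{fe2} and \cite[\S1.1]{cf}. Their Zariski closures are irreducible components of $\zar$. Apply Theorem \ref{main} to each of them.
\end{proof}

\end{document}
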